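\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cl}{\overline}
\DeclareMathOperator{\diam}{diam}

\title{Almost All Prime Ends of a Polynomial Julia Set Are Trivial}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F10; Secondary 30D40, 37F20, 37F50, 54F15}

\begin{document}

\begin{abstract}
Let $f$ be any polynomial with connected Julia set $J$. We show that, outside a set of external angles of Hausdorff dimension zero, each prime end impression is a single point at which $J$ is locally connected. The same holds at every repelling or parabolic periodic point. In particular, the Julia set of a polynomial is never an indecomposable continuum, which answers a question going back to Mayer and Rogers. The analytic input is the pseudo-Siegel bounds of Dudko--Lyubich and Dudko--Luo--Zhang.
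\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a polynomial of degree $d\geq2$ with connected filled Julia set $K$, and let $J=\partial K$. The prime ends of $U=\Ch\setminus K$ are labelled by external angles $\theta\in\T=\mathbb{R}/\mathbb{Z}$; we write $I(\theta)$ for their impressions. By the theorem of Carath\'eodory and Torhorst, $J$ is locally connected exactly when all impressions are points. This fails for polynomials with Cremer points, and for some with Siegel disks or infinitely many renormalizations. We ask how much of it always survives.

Rempe \cite{rempe} characterized local connectivity of an arbitrary full continuum \emph{at a given point} by means of prime ends, citing Julia sets as motivation. For Julia sets, the known results need hypotheses on the dynamics. Without irrationally indifferent cycles, $J$ is locally connected at all periodic points \cite{kiwi}, and it is locally connected everywhere if all cycles are repelling and $f$ is at most finitely renormalizable \cite{kvs}. Some quadratic Cremer polynomials have trivial impressions at almost every angle \cite{bbco}.

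For a general polynomial, it was not known whether even one impression is trivial. Indeed, it was not known whether an impression can be all of $J$. That is equivalent to $J$ being \emph{indecomposable}, i.e.\ not a union of two proper subcontinua \cite{mayerrogers,cmr}; see \cite{gomes} for a recent account of this problem. Blokh and Oversteegen \cite{uniCremer} isolated another possible pathology, the \emph{red dwarf} Julia sets, in which every impression contains a Cremer point. Their existence is posed as a problem in \cite{bbco}.

\begin{defn}[Tame points]
A point $z\in J$ is \emph{tame} if every impression that contains $z$ is equal to $\{z\}$.
\end{defn}

\begin{thm}[Prime ends of Julia sets]\label{thm:main}
Let $f$ be a polynomial with connected Julia set.
\begin{enumerate}
\item[(a)] There is a set $E\subset\T$ of Hausdorff dimension zero such that, for all $\theta\notin E$, the impression $I(\theta)$ is a single tame point.
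\item[(b)] All repelling and parabolic periodic points, and all their iterated preimages, are tame.
\end{enumerate}
Both $K$ and $J$ are locally connected at every tame point.
\end{thm}

\begin{remark}
The proof shows that $E$ even has packing dimension zero.
\end{remark}

\begin{cor}[No indecomposable Julia sets]\label{cor:main}
Every connected polynomial Julia set $J$ is decomposable. It is locally connected at all points of a dense $G_\delta$ set of full harmonic measure, and every impression is nowhere dense in $J$. There are no red dwarf Julia sets.
\end{cor}

The main obstacle is that an irrationally indifferent point might lie in a large set of impressions. The following result shows that the impressions that come near such a point are permuted as by an irrational rotation.

\begin{thm}[Positions around an indifferent point]\label{thm:positions}
Suppose that $f$ has a fixed point $z_0$ with multiplier $e^{2\pi i\alpha}$, where $\alpha$ is irrational. Then there are a continuum $H\subset K$ with $f(H)=H$ and a continuous monotone map $\pi:\T\to\T$ of degree one with the following properties.
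\begin{enumerate}
\item[(a)] $H$ contains $z_0$, and the closure of its Siegel disk if there is one. It contains no attracting, repelling or parabolic periodic point.
\item[(b)] If $I(\theta)\cap I(\theta')\not\subset H$, then $\pi(\theta)=\pi(\theta')$.
\item[(c)] If $I(\theta)$ contains a non-critical point of $H$, then $\pi(d\theta)=\pi(\theta)+\alpha$.
\end{enumerate}
\end{thm}

The set $H$ is a version of the \emph{mother hedgehog} \cite{perezmarco,childers}. Dudko and Lyubich \cite{dl} constructed it for quadratic polynomials. Dudko, Luo and Zhang \cite{dlz} did so for limits of polynomials having all critical points on the boundary of a Siegel disk. We pass from their bounds to arbitrary polynomials by a maximum principle, following the method that Buff, Ch\'eritat and Roesch \cite{bcr} devised for the conformal radius. These three preprints are used only in the Appendix, where we state what we need from them. The other borrowed ideas are a fixed point theorem from \cite{bfmot} and the counting of inverse branches from \cite{lyubich,briendduval}.

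\subsection*{Basic notation}
We write $\sigma(\theta)=d\theta$, and $R_\theta$ for the external ray of angle $\theta$. The \emph{hull} of a compact set is its union with its bounded complementary components. The set of critical values of all iterates of $f$ is denoted by $P$. A point is \emph{precritical} if its orbit contains a critical point. As in \cite{rempe}, a space is \emph{locally connected at $z$} if $z$ has arbitrarily small connected neighborhoods, not necessarily open.

\subsection*{Organization of the article}
Section \ref{sec:prelim} collects preliminaries. We construct $H$ in Section \ref{sec:hedgehog}, and prove Theorem \ref{thm:positions} in Section \ref{sec:legs}. Section \ref{sec:chains} treats chains of intersecting impressions and proves Theorem \ref{thm:main}(b). The dimension estimate is in Section \ref{sec:dimension}. The Appendix contains the maximum principle.

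\section{Impressions and local connectivity}\label{sec:prelim}

We refer to \cite{milnor,pommerenke} for background. The impressions are continua that cover $J$, and $f(I(\theta))=I(\sigma\theta)$. The set $\{(\theta,z):z\in I(\theta)\}$ is closed. Periodic rays land at repelling or parabolic periodic points. Each such point is the landing point of finitely many rays, at least one, all periodic.

\begin{lem}[Local connectivity at tame points]\label{lem:tame}
If $z$ is tame, then $K$ and $J$ are locally connected at $z$.
\end{lem}
\begin{proof}
For $K$ this follows from \cite[Theorem 1.3]{rempe}, since the point of a trivial impression is vacuously strongly minimal. For $J$, cover the compact set $\{\theta:I(\theta)=\{z\}\}$ by the interiors of finitely many short closed arcs, each of which meets it. The union of the impressions over these arcs is small and connected, and it contains all points of $J$ near $z$.
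\end{proof}

\subsection*{Preimages and invariant continua}
We use three standard facts without further comment.
\begin{itemize}
\item If $C$ is connected, then $f^{-n}(C)$ has finitely many components, each mapped onto $C$.
\item Each bounded complementary component of a compact subset of $K$ lies in a Fatou component.
\item If $V$ is a bounded Jordan domain that meets $J$, and $V'\Subset V$, then the images of $V'$ under the univalent branches of $f^{-n}$ on $V$ have diameters tending to zero uniformly as $n\to\infty$.
\end{itemize}

\begin{thm}[{\cite[Theorem 7.5.2]{bfmot}}]\label{thm:bfmot}
Let $g$ be a polynomial with connected Julia set, and let $Y\subset J(g)$ be a non-degenerate continuum with $g(Y)\subset Y$. Then the hull of $Y$ contains an invariant parabolic Fatou component, or a fixed point at which no fixed ray lands.
\end{thm}

\section{Hedgehogs}\label{sec:hedgehog}

An irrational number is \emph{noble} if its continued fraction ends in an infinite string of ones. A polynomial Siegel disk with such a rotation number is a Jordan domain with a critical point on its boundary (Shishikura, Zhang \cite{zhang}). The following is proved in the Appendix.

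\begin{prop}[Uniform injectivity]\label{prop:holder}
For each $d\geq2$ there is $\kappa>0$ with the following property. If $g$ is monic of degree $d$ and has a Siegel disk $Z$, centered at the fixed point $0$, with noble rotation number, then
\[ |g(x)-g(y)|\geq\kappa|x-y|^d\qquad\text{for all }x,y\in\cl Z. \]
\end{prop}

In this section and the next, $f$ is as in Theorem \ref{thm:positions}. We normalize so that $f$ is monic and $z_0=0$. Choose noble numbers $\alpha_k\to\alpha$, put
\[ f_k(z)=f(z)+(e^{2\pi i\alpha_k}-e^{2\pi i\alpha})z, \]
and let $Z_k$ be the Siegel disk of $f_k$ at $0$. Passing to a subsequence, $\cl{Z_k}$ converges in the Hausdorff metric to a continuum $H\subset K$. It contains $0$ and a critical point $c$. By Proposition \ref{prop:holder}, $f:H\to H$ is a homeomorphism.

Attracting cycles persist under perturbation, so $H$ meets no attracting basin. Hence no precritical point of $H$ is periodic, and each forward or backward orbit in $H$ is critical only finitely often. If $f$ has a Siegel disk $\Delta$ at $0$, then $H$ meets every invariant curve in $\Delta$, so $\cl\Delta\subset H$. In either case $H\cap J\neq\emptyset$.

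Let $\Omega$ be the component of $\Ch\setminus H$ containing $\infty$; it contains $U$ and $J\setminus H$. Let $\psi:\Ch\setminus\cl\D\to\Omega$ be the Riemann map with the usual normalization at $\infty$, and measure arguments in $\T$.

\begin{lem}[Rotation of prime ends]\label{lem:rotation}
There is a continuous monotone map $h:\T\to\T$ of degree one such that $\rho=h\circ\arg\circ\psi^{-1}$ has the following property. If $p\in H$ is not critical and $z\to p$ with $z,f(z)\in\Omega$, then $\rho(f(z))-\rho(z)\to\alpha$.
\end{lem}
\begin{proof}
Let $\psi_k$ be the corresponding Riemann map onto $\Ch\setminus\cl{Z_k}$, so that $\psi_k\to\psi$ locally uniformly. Let $h_k(t)$ be the internal angle of $\psi_k(e^{2\pi it})\in\partial Z_k$.

Let $\omega$ and $\omega'$ be the equilibrium measures of $\cl{Z_k}$ and $f_k^{-1}(\cl{Z_k})$. For an arc $A\subset\partial Z_k$ we have
\[ \omega(f_k(A))=d\,\omega'(A)\leq d\,\omega(A). \]
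If $A$ has internal length at least $\varepsilon$ and $k$ is large, then its first $N=N(\varepsilon,\alpha)$ iterates cover $\partial Z_k$. So $\omega(A)\geq 1/(Nd^N)$. Thus the $h_k$ are equicontinuous, and we may assume that they converge uniformly to a map $h$.

Let $B$ be a disk around $p$ on which $f_k$ is injective for all large $k$. If $x$ is close to $p$, $k$ is large and $f_k(x)=f_k(y)$ with $y\in\cl{Z_k}$, then $y\in B$ by Proposition \ref{prop:holder}, so $x=y$. Hence $f_k^{-1}(\cl{Z_k})$ and $\cl{Z_k}$ agree in a fixed neighborhood of $p$.

Now suppose that $z,f(z)\in\Omega$ and that $\delta=|z-p|$ is small. For large $k$, join $z$ by a segment to a nearest point $x_k\in\partial Z_k$. This segment and its image under $f_k$ have diameter $O(\delta)$, and they meet $\cl{Z_k}$ only at $x_k$ and $f_k(x_k)$. By Beurling's estimate, their preimages under $\psi_k$ have diameter $O(\sqrt\delta)$, uniformly in $k$. The internal angles of $x_k$ and $f_k(x_k)$ differ by $\alpha_k$. Let $k\to\infty$, and then $\delta\to0$.
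\end{proof}

\begin{cor}[Periodic objects in $H$]\label{cor:periodic}
The set $H$ contains no repelling or parabolic periodic point. It meets no periodic Fatou component other than $\Delta$.
\end{cor}
\begin{proof}
Suppose that a ray of period $q$ lands at a point of $H$. It converges to a prime end of $\Omega$, so $\rho$ has a limit along it. Lemma \ref{lem:rotation} then gives $q\alpha=0$ in $\T$, which is false.

So $H$ meets no parabolic basin. Any other Siegel disk is separated from $0$ by two periodic rays and their common landing point, by \cite[Theorem 3.3]{goldbergmilnor} applied to an iterate. Hence $H$ does not meet it either.
\end{proof}

\section{Legs and positions}\label{sec:legs}

We now build barriers that join $H$ to $\infty$ and that no external ray can cross.

\begin{defn}[Legs]
A \emph{leg} is a connected set $\ell\subset K\cap\Omega$ such that $\ell$ contains the landing point of an external ray, and $\cl\ell\cap H$ is a finite non-empty set of precritical points.
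\end{defn}

\begin{lem}[Position of a leg]\label{lem:position}
If $\ell$ is a leg, then $\rho(z)$ has a limit as $z\in\ell$ tends to $H$. We call it the \emph{position} of $\ell$. Legs with different positions are disjoint.
\end{lem}
\begin{proof}
Pick $p\in H\cap J$ whose orbit contains neither a critical point nor a point of $\cl\ell$. Any point of $H\cap J$ has an iterate with this property. Take $z_k\in U$ with $z_k\to p$ and $\rho(z_k)\to t$. By Lemma \ref{lem:rotation}, $\rho(f^n(z_k))\to t+n\alpha$ for each $n$.

Follow the external ray from $\infty$ to $f^n(z_k)$, and then a segment to the nearest point of $H$. For large $k$ this curve avoids $\ell$. It ends at a prime end of $\Omega$ where $h$ is close to $t+n\alpha$. The values of $h$ obtained in this way are dense in $\T$. If $\psi^{-1}(\ell)$ accumulated at two points of the circle with different values of $h$, then two such curves would separate $\ell$, a contradiction.

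The last claim holds because the union of two intersecting legs is a leg.
\end{proof}

\begin{prop}[Existence of legs]\label{prop:legs}
There exists a leg.
\end{prop}
\begin{proof}
We shall follow a chain of preimages of $H$ that converges to an accessible point.

Let $X$ be the closure of $f^{-1}(H)\setminus H$. Since $f|_H$ is a homeomorphism, $X\cap H$ is exactly the set of critical points in $H$. The map $f:X\to H$ is open, because every point near the image of a critical point has at least two preimages near that critical point, and at most one of them is in $H$. So every non-empty open and closed subset of $X$, and hence every component of $X$, is mapped onto $H$. Let $L$ be the component containing $c$.

Every orbit visits $L$ only finitely often: after the first visit it stays in $H$, and $L\cap H$ is a finite set of non-periodic points. Also, $L$ meets no periodic Fatou component. Indeed, by Corollary \ref{cor:periodic} that component would be $\Delta\subset H$, which contains no critical point.

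\smallskip\noindent\emph{Claim 1.} There are an iterate $F$ of $f$, a continuum $C\subset K$, and points $a,b_1,b_2\in C$ such that
\begin{itemize}
\item $b_1\neq b_2$ and $F(b_1)=F(b_2)=a$;
\item $F(C)\subset H$, and $C\cap H$ is a finite non-empty set of precritical points;
\item the hull of $C$ is disjoint from $P$.
\end{itemize}

\smallskip\noindent\emph{Proof.}
Let $c_{-j}=(f|_H)^{-j}(c)$, and let $L_j$ be the component of $f^{-j}(L)$ containing $c_{-j}$. Then $f^{j+1}(L_j)=H$. Fix a large $j$, and put $a=c_{-j}$ and $F=f^{2j+2}$.

Choose $b,b_2\in L_j$ with $f^{j+1}(b)=a$ and $f^{j+1}(b_2)=c_{-2j-1}$. Then $b\notin H$, since otherwise $c_{-j-1}=f^j(b)\in L\cap H$, which is false for large $j$. Let $L'$ be the component of $f^{-(j+1)}(L_j)$ containing $b$, and choose $b_1\in L'$ with $f^{j+1}(b_1)=b$. The first two properties hold for $C=L_j\cup L'$.

Only finitely many Fatou components meet $P$, and each is eventually periodic. Choose one boundary point of each. For all large $n$, the set $f^{-n}(L)$ avoids $P$, these components, and the chosen points. So for large $j$ the same is true of $C$. If a bounded complementary component of $C$ met $P$, it would be one of these Fatou components, and $C$ would contain its boundary. This is impossible. \hfill$\triangle$

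\smallskip
For each word $w$ in the letters $1,2$, define a branch $\Phi_w$ of $F^{-|w|}$ near the hull of $C$ by
\[ \Phi_\emptyset=\mathrm{id},\qquad \Phi_{wi}(a)=\Phi_w(b_i). \]
By induction, $F\circ\Phi_{iw}=\Phi_w$, and different words of equal length give different branches. The continua $\Phi_w(C)$ and $\Phi_{wi}(C)$ intersect.

\smallskip\noindent\emph{Claim 2.} There are $M>0$ and a one-sided subshift $\Sigma$ of positive entropy such that $\diam\Phi_w(C)\leq M(0.9)^{|w|}$ for every word $w$ occurring in $\Sigma$.

\smallskip\noindent\emph{Proof.}
Fix a large $m$ and a bounded Jordan domain $V\supset C$ containing no critical value of $F^m$. Declare $w$ \emph{forbidden} if $\Phi_w$ extends univalently to $V$ and either $\Phi_w(V)$ contains a critical value of $F$, or $\diam\Phi_w(C)>M(0.9)^{|w|}$. If $w$ has no forbidden subword, then $\Phi_w$ extends to $V$ by induction on $|w|$, and so it satisfies the required estimate.

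For words of length $n$, the sets $\Phi_w(V)$ are pairwise disjoint and lie in a fixed disk. So the first alternative occurs at most $\deg F$ times, and never if $n<m$. By Koebe's theorem, $\sum(\diam\Phi_w(C))^2$ is bounded by a constant $C_V$ independent of $n$. So the second alternative occurs at most $C_VM^{-2}(5/4)^n$ times. Choosing first $m$ and then $M$ large, the number $u_n$ of forbidden words of length $n$ satisfies $\sum_nu_n(2/3)^{n-1}\leq1/2$.

We now count as in \cite{miller}. If $W_n$ is the number of words of length $n$ without forbidden subwords, then $W_{n+1}\geq2W_n-\sum_ku_kW_{n+1-k}$. By induction, $W_{n+1}\geq\frac32W_n$. So the sequences without forbidden subwords form a subshift of entropy at least $\log\frac32$. \hfill$\triangle$

\smallskip
For $\omega\in\Sigma$, the continua $C_n(\omega)=\Phi_{\omega_1\dots\omega_n}(C)$ converge to a point $x(\omega)\in K$. The map $x$ is continuous and semiconjugates the shift $\tau$ to $F$. Push forward an ergodic measure of positive entropy on $\Sigma$ to obtain an ergodic $F$-invariant measure $\mu$. No $x(\omega)$ lies in an attracting basin, because no preimage of $H$ meets one. Hence $\mu$ gives no mass to critical points of $F$.

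Suppose that $1\omega,2\omega\in\Sigma$ and that $x(1\omega)=x(2\omega)$ is not critical. Then for large $n$ the points $\Phi_{1\omega_1\dots\omega_n}(a)$ and $\Phi_{2\omega_1\dots\omega_n}(a)$ lie in a disk on which $F$ is injective, and they have the same image. So they coincide, which is impossible. Thus $x(\omega)$ and $\tau\omega$ together determine $\omega_1$ almost surely. Since $\tau\omega$ alone does not, $F$ is not invertible modulo $\mu$.

It follows that $\mu(H)=0$ and that $\mu$ has positive entropy. So $\mu$ lives on $J$, and by Ruelle's inequality it has positive Lyapunov exponent. By Przytycki's theorem \cite{przytycki}, $\mu$-almost every point is then the landing point of an external ray.

Choose $\omega$ such that $x(\omega)$ is a landing point outside $H$. The continuum $\{x(\omega)\}\cup\bigcup_{n\geq0}C_n(\omega)$ meets $H$ in a finite non-empty set of precritical points, since only finitely many $C_n(\omega)$ meet $H$. Remove $H$ from it. By the boundary bumping theorem, the component containing $x(\omega)$ is a leg.
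\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positions}]
Part (a) was proved in Section \ref{sec:hedgehog}.

Let $\ell$ be a leg, let $p\in\cl\ell\cap H$, and let $p'\in H$ be the preimage of $p$. Some component of $f^{-1}(\ell)$ accumulates at $p'$, and this component is a leg. If $p'$ is not critical, its position is that of $\ell$ minus $\alpha$, by Lemma \ref{lem:rotation}. Repeating this, we find legs $\ell_n$ with positions $t_n=t_0-n\alpha$ for $n\geq0$. We replace them by their closures in $\Omega$.

Let $R_{a_n}$ be a ray that lands on $\ell_n$, and put $\Gamma_n=R_{a_n}\cup\ell_n$. By Lemma \ref{lem:position}, the sets $\psi^{-1}(\Gamma_n)$ are pairwise disjoint. Each is connected, runs from $\infty$ to the unit circle, and accumulates on the circle only within $h^{-1}(t_n)$. So the angles $a_n$ have the same cyclic order as the $t_n$. As the $t_n$ are dense, $a_n\mapsto t_n$ extends to a continuous monotone map $\pi$ of degree one.

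A ray $R_\theta$ with $\theta\in(a_m,a_n)$ does not meet $\Gamma_m\cup\Gamma_n$. Hence all these rays lie in the sector of $\Omega$ between $\Gamma_m$ and $\Gamma_n$. In the coordinate $\psi^{-1}$, this sector accumulates on the circle only within $h^{-1}([t_m,t_n])$.

If $\pi(\theta)\neq\pi(\theta')$, then four of the $\Gamma_n$ enclose $R_\theta$ and $R_{\theta'}$ in two sectors whose closures in $\Omega$ are disjoint. Since $J\setminus H\subset\Omega$, this proves (b).

Finally, let $p\in I(\theta)\cap H$ be non-critical. Take points $z_k\in U$ that tend to $p$ and whose angles tend to $\theta$. Using arbitrarily narrow sectors, we see that $\rho(z_k)\to\pi(\theta)$, and likewise $\rho(f(z_k))\to\pi(\sigma\theta)$. So (c) follows from Lemma \ref{lem:rotation}.
\end{proof}

\section{Chains of impressions}\label{sec:chains}

Now let $f$ be any polynomial with connected Julia set. Replacing $f$ by an iterate does not affect Theorem \ref{thm:main}, so we assume that its finitely many irrationally indifferent periodic points are fixed. Let $H_i$, $\pi_i$ and $\alpha_i$ be the data that Theorem \ref{thm:positions} attaches to them; there may be none. By parts (a) and (c) of that theorem,
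\begin{equation}\label{eq:rotation}
\pi_i(\sigma^{n+1}\theta)=\pi_i(\sigma^n\theta)+\alpha_i\quad\text{for all large }n
\end{equation}
whenever some iterate of $I(\theta)$ meets $H_i$.

A \emph{cut of the first kind} consists of two periodic rays and their common landing point. Periodic attracting and parabolic components $B$ are Jordan domains \cite{roeschyin}, and repelling periodic points are dense in $\partial B$ \cite{przytyckizdunik}. A \emph{cut of the second kind} consists of two such points, an arc in $B$ joining them, and a ray landing at each.

A cut has two open \emph{sides}. It \emph{splits} a set that meets both of them. If $R_\theta$ is not part of the cut, then $I(\theta)$ lies in the closure of one side.

\begin{lem}[Splitting invariant continua]\label{lem:split}
Let $\Theta\subset\T$ satisfy $\sigma^q(\Theta)\subset\Theta$, and suppose that each $\pi_i$ is constant on $\Theta$. Suppose that the closure $Y$ of $\bigcup_{\theta\in\Theta}I(\theta)$ is a non-degenerate continuum, and let $p\in J$. Then $Y$ is split either by a cut of the first kind whose rays are not fixed by $f^q$, or by a cut of the second kind that avoids $p$.
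\end{lem}
\begin{proof}
Each point of $Y$ lies in some $I(\theta)$ with $\theta\in\cl\Theta$, and $\pi_i$ is constant on $\cl\Theta$. By \eqref{eq:rotation}, $Y$ is disjoint from every $H_i$. So its hull contains no Cremer point and no Siegel disk.

Apply Theorem \ref{thm:bfmot} to $f^q$. If the hull contains an attracting or parabolic component $B$, then $\partial B\subset Y$, and any cut of the second kind through $B$ splits $Y$. We can choose one that avoids $p$.

Otherwise $Y$ contains a repelling or parabolic fixed point $x$ of $f^q$ whose rays are rotated. Near $x$, each sector between these rays is mapped to a different sector. Since $Y$ is invariant and has other points arbitrarily close to $x$, it meets two different sectors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
First let $\sigma^q\theta=\theta$, and let $p$ be the landing point of $R_\theta$. If $I(\theta)$ were non-degenerate, Lemma \ref{lem:split} would split it by a cut that does not contain $R_\theta$. This is impossible, so periodic angles have trivial impressions. In particular, no cut splits any impression.

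Now let $p$ be a repelling or parabolic periodic point, and let $f^q$ fix the rays landing at $p$. Suppose that $I(\theta)\ni p$ is non-degenerate, and put $\Theta=\{\sigma^{qn}\theta:n\geq0\}$. All the impressions over $\Theta$ contain $p$, and $p\notin H_i$. So each $\pi_i$ is constant on $\Theta$, by Theorem \ref{thm:positions}(b). Lemma \ref{lem:split} gives a cut that avoids $p$ and splits $Y$. But all these impressions lie in the closure of the side containing $p$, a contradiction.

Hence $p$ is tame. Preimages of tame points are tame, since $f$ is finite-to-one.
\end{proof}

Call two angles \emph{equivalent} if they are joined by a finite sequence of angles in which consecutive impressions intersect. The equivalence classes are $\sigma$-compact, and $\sigma$ maps each class into a class.

\begin{prop}[Classes are negligible]\label{prop:null}
If $\nu$ is an ergodic $\sigma$-invariant probability measure of positive entropy, then every class has $\nu$-measure zero.
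\end{prop}
\begin{proof}
The set of angles satisfying \eqref{eq:rotation} is $\nu$-null. Otherwise $\pi_i\circ\sigma=\pi_i+\alpha_i$ almost everywhere, so $\pi_i$ pushes $\nu$ forward to Lebesgue measure. Being monotone, $\pi_i$ has only countably many non-trivial fibers. It would then be an isomorphism between $(\sigma,\nu)$ and a rotation, which has zero entropy.

Let $N=\bigcup_{i,n}f^{-n}(H_i)$, and let $\Theta$ be a class. Suppose first that some impression over $\Theta$ meets $N$. Given $\theta\in\Theta$, choose a chain $\theta=\theta_0,\dots,\theta_k$ in which $I(\theta_k)$ is the first impression to meet $N$. Consecutive impressions intersect outside $N$, so $\pi_i(\sigma^n\theta_0)=\pi_i(\sigma^n\theta_k)$ for all $i$ and $n$. Hence $\theta$ satisfies \eqref{eq:rotation} for some $i$, and $\nu(\Theta)=0$.

Suppose next that all impressions over $\Theta$ avoid $N$, and that $\nu(\Theta)>0$. Then each $\pi_i$ is constant on $\Theta$. By Poincar\'e recurrence, $\sigma^q(\Theta)\subset\Theta$ for some $q\geq1$. Since $\nu$ has no atoms, $\Theta$ is uncountable.

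By Theorem \ref{thm:main}(b), no impression over $\Theta$ contains a repelling or parabolic periodic point; otherwise $\Theta$ would be the finite set of angles landing there. So the union of these impressions, which is connected, avoids every cut. Its closure $Y$ is therefore split by no cut, and $Y$ is a point by Lemma \ref{lem:split}. This point is periodic and lies in $J\setminus N$, so it is repelling or parabolic, a contradiction.
\end{proof}

\section{The exceptional set}\label{sec:dimension}

Let $S(\theta)$ be the union of all impressions that meet $I(\theta)$. It is a continuum, it depends upper semicontinuously on $\theta$, and $f(S(\theta))\subset S(\sigma\theta)$. It is a point exactly when $I(\theta)$ is a tame point. For $p\in J$, the closed set
\[ A(p)=\{\theta:p\in S(\theta)\} \]
lies in a single class.

To each $v\in P$ we attach a point $v^*\in J$. We take $v^*=v$ if $v\in J$, and otherwise we take a boundary point of the Fatou component of $v$. Let $A_L$ be the union of the sets $A(v^*)$ over the critical values $v$ of $f^L$; there are at most $dL$ of these. If $\theta\notin A_L$, then the hull of $S(\theta)$ contains no critical value of $f^L$. So $S(\theta)$ lies in a Jordan domain that contains none either.

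From now on we represent angles by their sequences of digits $\theta_1\theta_2\dots$ in base $d$, and work in the compact space of these sequences.

\begin{lem}[Few impressions pass near a point]\label{lem:complexity}
For each $\delta>0$ there is $C_\delta$ such that, for all $p\in J$ and $n\geq1$, the elements of $A(p)$ have at most $C_\delta e^{\delta n}$ different initial words of length $n$.
\end{lem}
\begin{proof}
The map $(f,\sigma)$ acts on the compact set $\{(p,\theta):p\in S(\theta)\}$, and $(J,f)$ is a factor of this system. If the lemma fails, then the topological entropy relative to this factor is positive. By the conditional variational principle \cite{ledrappierwalters}, \cite[Section 6.8]{downarowicz}, there is an ergodic measure $m$ whose entropy relative to the factor is positive. In terms of conditional Shannon entropy $\mathcal H$,
\[ 0<\lim_{n\to\infty}\tfrac1n\mathcal H_m(\theta_1\dots\theta_n\mid p)\leq\mathcal H_m(\theta_1\mid\sigma\theta,p). \]
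In particular, the distribution $\nu$ of $\theta$ is ergodic and has positive entropy. By Proposition \ref{prop:null}, $\sigma\theta\notin A_1$ almost surely.

If $\sigma\theta\notin A_1$, choose a Jordan domain $V\supset S(\sigma\theta)$ without critical values. The $d$ preimages of $R_{\sigma\theta}$ end in $d$ different components of $f^{-1}(V)$. So the corresponding sets $S(\cdot)$ are pairwise disjoint, and only one of them contains $p$. Thus $\sigma\theta$ and $p$ determine $\theta_1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
It suffices to show that, for each $\varepsilon>0$, the set $E_\varepsilon=\{\theta:\diam S(\theta)\geq\varepsilon\}$ has upper box dimension zero.

Fix $\delta>0$ and a large $L$. Let $\mathcal W$ be the set of initial words of length $L$ of elements of $A_L$. By Lemma \ref{lem:complexity}, $\#\mathcal W\leq dLC_\delta e^{\delta L}$. Call $i$ a \emph{free time} of $\theta$ if $\theta_{i+1}\dots\theta_{i+L}\notin\mathcal W$.

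By compactness there is $k\geq L$ with the following property. To each word $u$ of length $k$ that does not begin with an element of $\mathcal W$, we can assign bounded Jordan domains $V_u'\Subset V_u$ such that $V_u$ contains no critical value of $f^L$. Moreover, for all $\theta$ beginning with $u$, the domain $V_u'$ contains $S(\theta)$ and the part of $R_\theta$ below some fixed potential.

\smallskip\noindent\emph{Claim.} There is $n_0$ such that the following holds for every $\theta\in E_\varepsilon$ and every free time $i\geq n_0$. For some $j$ with $L\leq j<i$, the word $\theta_{i-j+1}\dots\theta_i$ belongs to a list of at most $d-1$ words that depends only on $j$ and $u=\theta_{i+1}\dots\theta_{i+k}$.

\smallskip\noindent\emph{Proof.}
Let $V^j$ be the component of $f^{-j}(V_u)$ containing $S(\sigma^{i-j}\theta)$. If none of $V^0,\dots,V^{i-1}$ contained a critical value of $f$, then $S(\theta)$ would lie in the image of $V_u'$ under a univalent branch of $f^{-i}$ on $V_u$. For large $i$ this contradicts $\theta\in E_\varepsilon$.

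So there is a first $j<i$ for which $V^j$ contains a critical value, and $j\geq L$ by the choice of $V_u$. For given $u$ and $j$, there are at most $d-1$ possibilities for $V^j$. The conformal map $V_u\to V^j$ lifts the ends of the rays with prefix $u$ to the ends of those with prefix $\theta_{i-j+1}\dots\theta_iu$. Hence it determines this word. \hfill$\triangle$

\smallskip
Let $N(n)$ be the maximum, over all words $u$ of length $k$, of the number of words $w$ of length $n$ such that $wu$ begins an element $\theta\in E_\varepsilon$. Fix $u$, let $n\geq n_0+L$, and read $w$ from the right.

If no time in $[n-L,n]$ is free, then the last $L$ digits of $w$ form a word in $\mathcal W$. Otherwise, let $i$ be the largest free time in this interval. The word $\theta_{i+1}\dots\theta_n$ is either empty, or a single digit followed by a prefix of a word in $\mathcal W$. Once it is known, the Claim applies at time $i$.

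In both cases we have described the last $m$ digits of $w$, for some $m\geq L$. For each $m$ there are at most $Q=(L+2)d^2\,\#\mathcal W$ possibilities. Therefore
\[ N(n)\leq Q\sum_{m=L}^{n}N(n-m). \]
If $L$ is large enough, then $Q\sum_{m\geq L}e^{-2\delta m}\leq1$, and by induction $N(n)=O(e^{2\delta n})$. So $E_\varepsilon$ is covered by $O(e^{2\delta n})$ arcs of length $d^{-n}$. Since $\delta$ was arbitrary, (a) follows.
\end{proof}

Together with Lemma \ref{lem:tame}, this completes the proof of Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:main}]
The diameter of the union of the impressions containing $z$ is an upper semicontinuous function of $z$. So the tame points form a $G_\delta$ set. It is dense by part (b) of Theorem \ref{thm:main}, and it has full harmonic measure by part (a). A non-trivial impression contains no tame point, so it is nowhere dense.

The closure of a small connected neighborhood of a tame point is a proper subcontinuum of $J$ with non-empty interior. Hence $J$ is decomposable. Finally, a fixed ray has a trivial impression, which is not a Cremer point. So $J$ is not a red dwarf.
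\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:holder}}

Fix a noble rotation number $\beta$. Let $\Lambda$ be the space of monic polynomials $g$ of degree $d$ with $g(0)=0$, $g'(0)=e^{2\pi i\beta}$, and marked critical points $c_1,\dots,c_{d-1}$. It is a closed algebraic hypersurface in $\C^{d-1}$. Let $Z_g$ be the Siegel disk at $0$. We say that $g$ is of \emph{Zakeri type} if all its critical points lie on $\partial Z_g$. For $d=2$ this is automatic.

\begin{thm}[Pseudo-Siegel bounds {\cite[Theorem 1.3]{dl}, \cite[Theorem A]{dlz}}]\label{thm:pseudo}
There is $K_d$, depending only on $d$, with the following property. If $g$ is of Zakeri type, then $\cl{Z_g}$ is contained in a closed $K_d$-quasidisk $\widehat Z$ whose interior contains no critical value of $g$.
\end{thm}

Here $\widehat Z$ is the pseudo-Siegel disk of top level. The cited statements emphasize that $g$ is injective on $\widehat Z$. The assertion about critical values is the part of its almost invariance that we need, and it comes from the construction (see \cite[Section 5]{dl}). The disk $\widehat Z$ arises by filling in parabolic fjords. Those belonging to a closest return $g^q$ stay many steps of $g^q$ away from the critical points of $g^q$ on $\partial Z_g$, whereas each critical value of $g$ is one step away from such a point.

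Suppose that $g$ is of Zakeri type and that $x,y\in Z_g$. Join $g(x)$ to $g(y)$ by an arc in the interior of $\widehat Z$, of diameter at most $r=C(K_d)|g(x)-g(y)|$. The inverse of $g|_{Z_g}$ extends to this interior, so the arc lifts to an arc from $x$ to $y$. The preimage of a disk of radius $r$ under $g$ has logarithmic capacity $r^{1/d}$. Hence $|x-y|\leq4r^{1/d}$. This proves Proposition \ref{prop:holder} for polynomials of Zakeri type, and we may assume that $d\geq3$.

\subsection*{Motion of Siegel disks}
A \emph{curve} will mean the normalization of a closed irreducible algebraic curve in $\Lambda$. Any $d-3$ or fewer algebraic equations that hold at a point of $\Lambda$ also hold along some curve through it. We use the following facts from \cite{bcr}.
\begin{enumerate}
\item[(B1)] The Riemann map $\phi_g:\cl\D\to\cl{Z_g}$ with $\phi_g(0)=0$ and $\phi_g'(0)>0$ depends continuously on $g$, and $\phi_g'(0)\to0$ as $g\to\infty$ (Lemmas 9 and 10).
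\item[(B2)] If some $c_i$ stays on $\partial Z_g$ over a domain in a curve, then $\partial Z_g$ moves holomorphically there. Such a motion extends to $\cl{Z_g}$, conformally on $Z_g$ and fixing $0$. Under a holomorphic motion, the set of indices $i$ with $c_i\in\partial Z_g$ is constant (Theorem 12, Lemmas 14 and 15).
\item[(B3)] If $\partial Z_g$ moves holomorphically near each boundary point of a small Jordan disk in a curve, then it does so in the disk (Lemma 16).
\item[(B4)] Consider the parameters for which a given set of critical points lies on $\partial Z_g$ and all the others are periodic. Among these, each parameter is the only one in some neighborhood with its relative internal angles of the former critical points (Lemma 18, based on a rigidity theorem of Zhang).
\end{enumerate}

Fix distinct points $\zeta,\zeta'\in\D$ and define
\[ M(g)=\max_{|u|=1}\frac{|\phi_g(u\zeta)-\phi_g(u\zeta')|^d}{|g(\phi_g(u\zeta))-g(\phi_g(u\zeta'))|}. \]
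This function is positive and continuous. By (B1) and Koebe's theorem, it tends to zero at infinity. By (B2), it is subharmonic wherever $\partial Z_g$ moves holomorphically. It remains to show that the supremum of $M$ over $\Lambda$ equals its supremum over the polynomials of Zakeri type. Starting from any $g$, we change the parameter finitely many times, and each change decreases $M$ by an arbitrarily small amount at most.

\smallskip\noindent\emph{Step 1: making all but one critical point periodic.}
Suppose that at most $d-3$ of the $c_i$ are periodic. Take a curve through $g$ on which they remain periodic. Let $g_1$ be a boundary point of the compact set where $M$ is maximal on this curve, and choose $j$ with $c_j\in\partial Z_{g_1}$. We claim that $c_j$ is periodic for parameters on the curve arbitrarily close to $g_1$.

Suppose not. By Montel's theorem, the functions $g\mapsto g^n(c_j)$ form a normal family near $g_1$. At $g_1$ the point $c_j$ is recurrent. The functions $g^n(c_j)-c_j$ have no zeros, so by Hurwitz's theorem $c_j$ is recurrent for all nearby $g$. Its orbit is thus always infinite, and it moves holomorphically together with its closure.

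This closure is a Jordan curve around $0$ on which $g$ is conjugate to a rotation. It contains a critical point, so it is $\partial Z_g$ \cite[Lemma 8]{bcr}. Hence $M$ is subharmonic near $g_1$, and so constant there. This contradicts the choice of $g_1$.

Repeating the argument, we reach a parameter with $d-2$ periodic critical points. The remaining one, say $c_1$, lies on $\partial Z_g$.

\smallskip\noindent\emph{Step 2: bringing the critical points to the boundary.}
Suppose that $c_1,\dots,c_k\in\partial Z_g$ satisfy relations $g^{m_i}(c_i)=c_1$, that the other critical points are periodic, and that $k<d-1$. Drop the condition on $c_{k+1}$, and take a curve through $g$ on which the remaining $d-3$ relations hold. Let $O$ be the component containing $g$ of the open subset of this curve where $c_{k+1}$ is not on the Siegel boundary.

On $O$, one of $c_1,\dots,c_k$ lies on the Siegel boundary, and hence so does $c_1$. By (B2), all of them do, and $M$ is subharmonic on $O$. So $M(g_1)\geq M(g)$ for some $g_1\in\partial O$. At every point of $\partial O$, all of $c_1,\dots,c_{k+1}$ lie on the Siegel boundary.

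There are arbitrarily small non-degenerate continua in $\partial O$ through $g_1$. Otherwise a small Jordan curve in $O$ would surround $g_1$, and (B3) and (B2) would give $c_{k+1}\notin\partial Z_{g_1}$. By (B4), the internal angle of $c_{k+1}$ relative to $c_1$ is not constant on such a continuum. So it takes a value $-m\beta$ with $m\geq0$. At that parameter we have the relation $g^m(c_{k+1})=c_1$, and $k$ has increased by one.

When $k=d-1$, we have reached a polynomial of Zakeri type. This completes the proof. \qed

\begin{thebibliography}{99}
\bibitem{bbco} A. Blokh, X. Buff, A. Ch\'eritat and L. Oversteegen, \emph{The solar Julia sets of basic quadratic Cremer polynomials}, Ergodic Theory Dynam. Systems 30 (2010).
\bibitem{bfmot} A. Blokh, R. Fokkink, J. Mayer, L. Oversteegen and E. Tymchatyn, \emph{Fixed point theorems for plane continua with applications}, Mem. Amer. Math. Soc. 224 (2013).
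\bibitem{uniCremer} A. Blokh and L. Oversteegen, \emph{The Julia sets of basic uniCremer polynomials of arbitrary degree}, Conform. Geom. Dyn. 13 (2009).
\bibitem{briendduval} J.-Y. Briend and J. Duval, \emph{Deux caract\'erisations de la mesure d'\'equilibre d'un endomorphisme de $P^k(\C)$}, Publ. Math. IH\'ES 93 (2001).
\bibitem{bcr} X. Buff, A. Ch\'eritat and P. Roesch, \emph{Biggest bounded type Siegel disks of monic polynomials include those that stick to all critical points}, arXiv:2606.24833.
\bibitem{childers} D. Childers, \emph{Are there critical points on the boundaries of mother hedgehogs?}, Fields Inst. Commun. 53 (2008).
\bibitem{cmr} D. Childers, J. Mayer and J. Rogers, \emph{Indecomposable continua and the Julia sets of polynomials, II}, Topology Appl. 153 (2006).
\bibitem{downarowicz} T. Downarowicz, \emph{Entropy in dynamical systems}, Cambridge University Press, 2011.
\bibitem{dlz} D. Dudko, Y. Luo and R. Zhang, \emph{Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468.
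\bibitem{dl} D. Dudko and M. Lyubich, \emph{Uniform a priori bounds for neutral renormalization}, arXiv:2210.09280.
\bibitem{goldbergmilnor} L. Goldberg and J. Milnor, \emph{Fixed points of polynomial maps. Part II}, Ann. Sci. \'Ecole Norm. Sup. 26 (1993).
\bibitem{gomes} E. Gomes, \emph{Indecomposable continua and the Julia sets of polynomial-like mappings}, arXiv:2312.17447.
\bibitem{kiwi} J. Kiwi, \emph{Real laminations and the topological dynamics of complex polynomials}, Adv. Math. 184 (2004).
\bibitem{kvs} O. Kozlovski and S. van Strien, \emph{Local connectivity and quasi-conformal rigidity of non-renormalizable polynomials}, Proc. London Math. Soc. 99 (2009).
\bibitem{ledrappierwalters} F. Ledrappier and P. Walters, \emph{A relativised variational principle for continuous transformations}, J. London Math. Soc. 16 (1977).
\bibitem{lyubich} M. Lyubich, \emph{Entropy properties of rational endomorphisms of the Riemann sphere}, Ergodic Theory Dynam. Systems 3 (1983).
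\bibitem{mayerrogers} J. Mayer and J. Rogers, \emph{Indecomposable continua and the Julia sets of polynomials}, Proc. Amer. Math. Soc. 117 (1993).
\bibitem{miller} J. Miller, \emph{Two notes on subshifts}, Proc. Amer. Math. Soc. 140 (2012).
\bibitem{milnor} J. Milnor, \emph{Dynamics in one complex variable}, third edition, Princeton University Press, 2006.
\bibitem{perezmarco} R. P\'erez-Marco, \emph{Fixed points and circle maps}, Acta Math. 179 (1997).
\bibitem{pommerenke} Ch. Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.
\bibitem{przytycki} F. Przytycki, \emph{Accessibility of typical points for invariant measures of positive Lyapunov exponents for iterations of holomorphic maps}, Fund. Math. 144 (1994).
\bibitem{przytyckizdunik} F. Przytycki and A. Zdunik, \emph{Density of periodic sources in the boundary of a basin of attraction for iteration of holomorphic maps: geometric coding trees technique}, Fund. Math. 145 (1994).
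\bibitem{rempe} L. Rempe, \emph{On prime ends and local connectivity}, Bull. London Math. Soc. 40 (2008); arXiv:math/0309022.
\bibitem{roeschyin} P. Roesch and Y. Yin, \emph{Bounded critical Fatou components are Jordan domains for polynomials}, Sci. China Math. 65 (2022).
\bibitem{zhang} G. Zhang, \emph{All bounded type Siegel disks of rational maps are quasi-disks}, Invent. Math. 185 (2011).
\end{thebibliography}

\end{document}
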